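\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Eone}{\mathbb{E}_1}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ol}[1]{\overline{#1}}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\begin{abstract}
We show that if the components of a finite-dimensional Borel simplicial complex are acyclic, then either some Borel set meets every component in a non-empty countable set, or $\Eone$ embeds continuously into the connectedness relation. The dichotomy between essential countability and $\Eone$ persists for countable unions of such relations, and also holds for Borel equivalence relations generated by graphs with an excluded topological minor. Behind these results is a characterization of essential countability that applies to all Borel equivalence relations.
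\end{abstract}

\title[Essential countability and dimension]{Essential countability of finite-dimensional equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

\subsection*{Basic notions}
Suppose that $E$ and $F$ are equivalence relations on Polish spaces $X$ and $Y$. A map $\rho \colon X \to Y$ is a \emph{homomorphism} if $x \mathrel{E} x'$ implies $\rho(x) \mathrel{F} \rho(x')$, a \emph{reduction} if the converse holds too, and an \emph{embedding} if it is moreover injective. We call $E$ \emph{countable} if its classes are countable, \emph{essentially countable} if it is Borel reducible to a countable Borel equivalence relation, \emph{smooth} if it is Borel reducible to equality on $2^\N$, and \emph{$\sigma$-smooth} if it is a countable union of smooth subequivalence relations. A set is \emph{$E$-complete} if it meets every class. The relation of eventual equality on $(2^\N)^\N$ is denoted by $\Eone$.

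A \emph{complex} on $X$ is a family $K$ of non-empty finite subsets of $X$ that contains the singletons and is closed under non-empty subsets. It is \emph{Borel} or \emph{analytic} if it is so as a subset of the space of finite sets. We write $E_K$ for the relation of lying in the same component of $K$. Fix a field $\Bbbk$, and say that a component is \emph{acyclic} if its reduced homology over $\Bbbk$ vanishes. Contractible components are acyclic. As acyclicity depends only on the characteristic, we assume that $\Bbbk$ is a prime field.

\subsection*{Treeable equivalence relations}
An equivalence relation is \emph{treeable} if it is of the form $E_K$ for a Borel complex of dimension at most one with acyclic components. Hjorth showed that an essentially countable treeable relation is countable on a complete Borel set [Hjo08, Theorem 6], and asked whether $\Eone$ is reducible to every other treeable relation [Hjo08, Question 13].

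Clemens, Lecomte, and Miller [CLM14] proved that every treeable relation that is not essentially countable admits a continuous homomorphism from $\Eone$ with prescribed behavior with respect to the graph metric. They obtained an embedding when the treeing is contained in an acyclic graph with $F_\sigma$ iterates. The same dichotomy was established for increasing unions of smooth relations by Kechris and Louveau [KL97], and for $\sigma$-smooth relations by de Rancourt and Miller [dRM25].

\subsection*{Higher dimensions}
For countable equivalence relations, treeability is only the first level of Gaboriau's hierarchy of geometric dimension [Gab02]. A product of two treeable relations, for instance, is two-dimensional but need not be treeable. We show that the dichotomy holds in every finite dimension, with no topological assumption.

\begin{introtheorem} \label{intro:dimension}
Suppose that $X$ is a Polish space and $K$ is a finite-dimensional Borel complex on $X$ with acyclic components. Then $E_K$ is Borel, and exactly one of the following holds:
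\begin{enumerate}
\item The relation $E_K$ is countable on an $E_K$-complete Borel set.
\item There is a continuous embedding of $\Eone$ into $E_K$.
\end{enumerate}
\end{introtheorem}

Hjorth's question is the case of dimension one. The graph metric, on which [CLM14] relies, is of no use beyond that case, as any treeing can be thickened to a two-dimensional complex whose components are contractible and have diameter one.

Trees are also the connected graphs containing no subdivision of a triangle, and the triangle can be replaced with any graph of cardinality at most $\mathfrak{c} = 2^{\aleph_0}$. Moreover, both generalizations survive the passage to countable unions. We say that a complex is \emph{thin} if each of its components either
\begin{enumerate}
\item[(a)] is finite-dimensional and acyclic, or
\item[(b)] has a $1$-skeleton containing no subdivision of the complete graph on $\mathfrak{c}$ vertices.
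\end{enumerate}

\begin{introtheorem} \label{intro:thin}
Suppose that $E$ is a Borel equivalence relation on a Polish space, and that $E$ is a countable union of subequivalence relations, each Borel reducible to $E_K$ for some thin analytic complex $K$. Then exactly one of the following holds:
\begin{enumerate}
\item The relation $E$ is essentially countable.
\item There is a continuous embedding of $\Eone$ into $E$.
\end{enumerate}
\end{introtheorem}

Both hypotheses are sharp: it is not enough in (a) that the star of each vertex be finite-dimensional, and $\mathfrak{c}$ cannot be replaced with a larger cardinal in (b).

\subsection*{Arbitrary Borel equivalence relations}
The argument behind Theorem \ref{intro:thin} needs no geometric assumption at all. A \emph{hull} for $E$ assigns to each non-empty finite subset $a$ of an $E$-class a countable subset $h(a)$ of a fixed Polish space, in such a way that the relation $v \in h(a)$ is Borel and subsets of distinct classes have disjoint hulls. A subset $P$ of an $E$-class is \emph{$h$-free} if $\bigcap_{x \in a} h(a \setminus \{x\}) = \emptyset$ for every finite set $a \subseteq P$ with at least two elements.

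\begin{introtheorem} \label{intro:hull}
Suppose that $E$ is a Borel equivalence relation on a Polish space. Then exactly one of the following holds:
\begin{enumerate}
\item The relation $E$ is essentially countable.
\item There is a continuous embedding of $\Eone$ into $E$, or every hull $h$ for $E$ has a non-empty perfect $h$-free set.
\end{enumerate}
\end{introtheorem}

This also gives the dichotomy for Borel median graphs of any dimension: if $h(a)$ is the finite set of vertices on geodesics between points of $a$, then no three-element set is $h$-free.

Unlike those of [CLM14], our proofs use forcing and effective descriptive set theory. We work with the topology of definable sets in a collapse extension, as in Kanovei [Kan97]. The connection between $\Eone$ and intersections of intermediate models appears in work of Larson and Zapletal [LZ20] and Shani [Sha21]. The idea of using the absence of $\Eone$ to find large closed sets, and then making them open in a finer topology, comes from Solecki's work on Polishable subgroups [Sol09]. The $\sigma$-smooth case is quoted from [dRM25].

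\subsection*{Organization}
In \S\ref{sec:prelim}, we set up the forcing framework. In \S\ref{sec:large}, we use the absence of $\Eone$ to produce what we call large pairs, and in \S\ref{sec:neutral}, we use these to find a point that is independent from a given pair of equivalent points over each of them. In \S\ref{sec:free}, we deduce the main technical theorem and Theorem \ref{intro:hull}. We prove Theorem \ref{intro:thin} and its sharpness in \S\ref{sec:complexes}, and Theorem \ref{intro:dimension} in \S\ref{sec:complete}.

\section{Preliminaries} \label{sec:prelim}

This section collects the outside results and the facts about generic extensions that we need.

\begin{theorem}[de Rancourt--Miller] \label{thm:dRM}
Suppose that $E$ is a $\sigma$-smooth Borel equivalence relation on a Polish space. Then $E$ is essentially countable or there is a continuous embedding of $\Eone$ into $E$.
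\end{theorem}

\begin{proof}
See [dRM25, Theorem 1].
\end{proof}

\begin{proposition} \label{prop:Eone}
The relation $\Eone$ is not essentially countable, and it embeds continuously into every Borel equivalence relation on a Polish space to which it is Borel reducible.
\end{proposition}

\begin{proof}
See [KL97, Proposition 1.4] and [CLM14, Proposition 2.15].
\end{proof}

For the effective theory, we refer to [HKL90]. Recall that the \emph{Gandy--Harrington topology} on $(\N^\N)^n$ is generated by the $\Sigma^1_1$ sets. It is Baire, and it makes the coordinate projections continuous and open. The \emph{low} points, those $x$ with $\omega_1^x = \omega_1^{\mathrm{CK}}$, form a dense $\Sigma^1_1$ set on which it is Polish.

Throughout, $M$ is a countable transitive model of ZFC containing codes for the Polish spaces, analytic sets, and Borel functions under discussion. As usual, finitely many axioms suffice, so no consistency assumption is involved. Let $G$ be $M$-generic for the Levy collapse of all ordinals of $M$, and let $W$ be the union of the models $M[G \cap \mathrm{Col}(\omega, {<}\alpha)]$ for $\alpha \in M$. Every set in $W$ is countable in $W$.

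A \emph{point} is a set of ordinals in $W$. Elements of Polish spaces and countable sequences of points, when they lie in $W$, are viewed as points through the usual codings. Given a point $a$, a set of points is \emph{$a$-definable} if it is definable over $(W, \in, M)$ from $a$ and elements of $M$. It is \emph{$a$-basic} if it is empty, or is the set of values of a name in $M[a]$ under the $M[a]$-generic filters in $W$. We omit $a$ when it is empty. Everything we prove relativizes to a point $w$, by replacing $M$ with $M[w]$. For a set $S$ of pairs, we write $S_a = \{b \mid (a,b) \in S\}$ and $S^b = \{a \mid (a,b) \in S\}$.

\begin{proposition} \label{prop:basic}
Suppose that $a$ is a point.
\begin{enumerate}
\item The $a$-definable points are those in $M[a]$, and every $a$-definable set is a union of $a$-basic sets.
\item The $a$-definable subsets of an $a$-basic set $B$ are indexed by a complete Boolean algebra in $M[a]$, the \emph{algebra of $B$}. The points of $B$ correspond to the $M[a]$-generic ultrafilters on it that lie in $W$.
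\item The basic sets are closed under definable subsets, definable images, and unions indexed in $M$. If $B$ is a basic set of pairs, then $B_a$ is $a$-basic.
\item If the projection of a definable set of pairs to the first coordinate is basic, then it has a basic subset with the same projection.
\end{enumerate}
\end{proposition}

\begin{proof}
Statements (1) and (2) are the standard consequences of the homogeneity of the collapse and the fact that $W$ is also a collapse extension of $M[a]$ (see [Jec03, Chapter 26] or [Kan97]). Statement (3) follows by considering sums and quotients of forcing notions. For (4), choose a basic subset projecting onto each element of the algebra of the projection for which one exists, and take the union.
\end{proof}

By (1), the quantifiers over definable sets in the definitions below can be restricted to basic sets, so the notions we introduce are themselves definable.

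Let $\tau_a$ denote the topology generated by the $a$-definable sets, and set $\tau = \tau_\emptyset$. \emph{Closures are taken with respect to $\tau$, or with respect to $\tau \times \tau$ in the case of sets of pairs.} Thus definable sets of points and definable rectangles are clopen, and definable functions are continuous. If $A$ and $B$ are basic, then a closed definable subset of $A \times B$ is determined by the definable rectangles that miss it, so such subsets are indexed by a set in $M$.

\begin{proposition} \label{prop:sections}
Suppose that $S$ is a definable set of pairs.
\begin{enumerate}
\item $(\ol{S})_a = \ol{S_a}$ and $(\ol{S})^b = \ol{S^b}$ for all points $a$ and $b$.
\item Every closed $a$-definable set disjoint from $S_a$ is of the form $F_a$, where $F$ is a closed definable set disjoint from $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $U$ is a definable set missing $S_a$, then $\{a' \mid S_{a'} \cap U = \emptyset\} \times U$ is a definable rectangle missing $S$. This gives (1). For (2), write the given set as $F_a$ with $F$ definable, delete all sections $F_{a'}$ that are not closed or that meet $S_{a'}$, and apply (1).
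\end{proof}

We write $b \perp_a c$, and say that $b$ and $c$ are \emph{independent over $a$}, if $M[a,b]$ and $M[a,c]$ are mutually generic extensions of $M[a]$. Equivalently, $b$ lies in no $\tau_a$-nowhere dense $(a,c)$-definable set.

\begin{proposition} \label{prop:indep}
Suppose that $a$, $b$, $c$, and $d$ are points.
\begin{enumerate}
\item If $b \perp_a c$, then $M[a,b] \cap M[a,c] = M[a]$, and $c' \perp_a b'$ for all points $b' \in M[a,b]$ and $c' \in M[a,c]$.
\item $b \perp_a (c,d)$ if and only if $b \perp_a c$ and $b \perp_{a,c} d$.
\item Every non-empty $a$-definable set contains some $b' \perp_a c$.
\item If $b \perp_a c$ and $S \ni (a,b,c)$ is definable, then there are definable sets $S_1 \ni (a,b)$ and $S_2 \ni (a,c)$ such that $(a',b',c') \in S$ whenever $(a',b') \in S_1$, $(a',c') \in S_2$, and $b' \perp_{a'} c'$.
\item If $b \perp_a c$ and $A \ni b$ is $(a,c)$-definable, then there is an $a$-definable set $U \ni b$ such that $A$ contains every $b' \in U$ with $b' \perp_a c$. If $A$ is closed, then $\ol{U} \subseteq A$.
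\end{enumerate}
\end{proposition}

\begin{proof}
Statements (1)--(3) follow from the product lemma and the existence of generic filters in $W$. The forcing theorem gives (4) for $a' = a$, and we then discard those $a'$ for which it fails. Statement (5) follows from (3) and (4).
\end{proof}

We will use (1)--(3) without comment.

\section{Large pairs} \label{sec:large}

In this section and the next, $E$ is a Borel equivalence relation on a Polish space $X$ to which $\Eone$ is not Borel reducible.

A \emph{frame} consists of a non-empty basic set $Y$, definable maps $\pi_0, \pi_1 \colon Y \to X$, and a definable action of a group $\Gamma \in M$ on $Y$, such that for all $\gamma \in \Gamma$, $i < 2$, and $y \in Y$:
\begin{itemize}
\item the points $\pi_0(y)$, $\pi_1(y)$, and $\pi_0(\gamma y)$ are $E$-related;
\item the orbit $\Gamma y$ has dense intersection with $[y]_i = \pi_i^{-1}(\pi_i(y))$.
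\end{itemize}
Note that $\tau$ and $\tau_{\pi_i(y)}$ agree on $[y]_i$, and that $M[\gamma y] = M[y]$. Fix a frame, let $\Delta$ denote the orbit equivalence relation of $\Gamma$, and write $y \mathrel{E} z$ for $\pi_0(y) \mathrel{E} \pi_0(z)$.

For $y, z \in Y$, we write $z \to_a y$ if every closed $a$-definable set containing $z$ meets $\Gamma y$. We write $y \sim z$ if $y \mathrel{E} z$ and $z \to_y y$.

\begin{proposition} \label{prop:arrow}
The relations $\to_a$ and $\sim$ are reflexive and $\Gamma$-invariant in each argument. Moreover:
\begin{enumerate}
\item The relation $\to_a$ is transitive, and implies $\to_{a'}$ if $a' \in M[a]$.
\item If $z \to_a y$ and $z \perp_a b$, then $z \to_{a,b} y$.
\item The relation $\sim$ is symmetric.
\item If $x \sim y \sim z$ and $x \perp_y z$, then $x \sim z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Invariance and (1) hold because translates of closed $a$-definable sets are closed and $a$-definable. Statement (2) follows from Proposition \ref{prop:indep}(5). By Proposition \ref{prop:sections}, we have $z \to_y y$ if and only if every closed definable set containing $(y,z)$ meets $\Delta$, which gives (3). For (4), note that $z \to_{y,x} y$ by (2), so $z \to_x y \to_x x$.
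\end{proof}

We say that a pair $(y,z) \in Y \times Y$ is \emph{large} if $y \mathrel{E} z$ and $z \to_y y^*$ for all $y^* \sim y$. Our goal in this section is to show that such pairs exist.

A \emph{step} is a triple $(y,u,y')$, where $y \sim y'$ and $u$ is an arbitrary point. A \emph{walk} is a finite or infinite sequence $p = (y_0, u_0, y_1, u_1, \ldots)$ of consecutive steps $e_k = (y_k, u_k, y_{k+1})$. We write $y_k^p$ for $y_k$ when necessary, $p_{\le k}$ for the part of $p$ ending at $y_k$, and $p_{\ge k}$ for the part beginning there. The walk is \emph{Markov} if $p_{\le k} \perp_{y_k} e_k$ for all $k$.

A point $z \in Y$ is \emph{good} for a Markov walk $p$ if $z \mathrel{E} y_0$ and $z \to_{p_{\le k}} y_k$ for all $k$. Proposition \ref{prop:arrow}(2) ensures that $y_{k+1} \to_{p_{\le k}} y_k$, so the requirement at $k+1$ implies that at $k$. In particular, $y_k$ is good for $p_{\le k}$, and therefore $y_0 \sim y_k$.

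Fix a closed set $D \subseteq X \times X \times \N^\N$ (in the usual topology), coded in $M$, whose projection is $E$. For $s \in \N^{<\N}$ and definable $U \subseteq Y$, let $G_{s,U}(p)$ denote the set of $z \in U$ that are good for $p$ and satisfy $(\pi_0(y_0), \pi_0(z), d) \in D$ for some $d$ extending $s$. These sets decrease as $p$ is lengthened. A finite Markov walk is \emph{$(s,U)$-stable} if $G_{s,U}(r) \neq \emptyset$ for every Markov walk $r$ extending it by one step.

Suppose that $L$ is a basic set of steps containing $(y, \emptyset, y)$ for all $y \in Y$. Consider the finite-support iteration that first adds $y_0 \in Y$ and then, given $y_k$, adds a step in $L$ beginning at $y_k$, using the algebra in $M[y_k]$ of the set of such steps. Its finite stages add exactly the finite Markov walks with steps in $L$, so these walks form a basic set. By applying Proposition \ref{prop:basic}(4) $\omega$ times, we can therefore fix $L$ so that whenever a finite Markov walk with steps in $L$ is not $(s,U)$-stable, this is witnessed by a step in $L$.

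Let $P$ denote the basic set of infinite walks added by the corresponding iteration. Let $\Q$ denote the set of finite sequences $(S_k)_{k<n}$ of definable subsets of $L$ through which some walk passes, in the sense that $e_k \in S_k$ for all $k < n$. A condition is strengthened by shrinking its terms and adding new ones. Some Markov walk passes through each condition, since we can choose the steps one at a time, independently, from among those that can be continued. Together with Proposition \ref{prop:indep}(4) and an induction, this shows that $\Q$ is dense in the iteration. In particular, its conditions determine a basis for $\tau$ on $P$.

Suppose that $q \in P$, and that $r$ is a Markov walk with $k$ steps, all in $L$, which ends at $y_k^q$ and is independent from $q$ over $y_k^q$. We then call the concatenation of $r$ and $q_{\ge k}$ a \emph{$k$-variant} of $q$.

\begin{proposition} \label{prop:walks}
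Suppose that $p \in P$.
\begin{enumerate}
\item $p_{\le k} \perp_{y_k} p_{\ge k}$ for all $k \in \N$.
\item Every $k$-variant $q$ of $p$ is in $P$, and $p$ is a $k$-variant of $q$.
\item If $G_{s,U}(p) \neq \emptyset$, then $p_{\le n}$ is $(s,U)$-stable for some $n \in \N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Once $p_{\le k}$ has been added, the remainder of the iteration is equivalent to the analog of $\Q$ for walks beginning at $y_k$, which belongs to $M[y_k]$. So (1) and (2) follow from the product lemma. For (3), consider a condition of length $n$. Either every Markov walk of length $n$ through it is $(s,U)$-stable, or there is a Markov walk $r$ of length $n+1$ through it, with steps in $L$, for which $G_{s,U}(r) = \emptyset$. In the latter case, a stronger condition forces that $G_{s,U}(p) = \emptyset$. So (3) follows by genericity.
\end{proof}

The next proposition is the only place in this section or the next where the assumption on $\Eone$ is used directly. The construction is in the spirit of [CLM14, Proposition 2.13].

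\begin{proposition} \label{prop:fusion}
There are $p, q \in P$ with $y_0^p \mathrel{E} y_0^q$ such that every closed $q$-definable set containing $p$ contains $k$-variants of $q$ for arbitrarily large $k$, and likewise with $p$ and $q$ interchanged.
\end{proposition}

\begin{proof}
Call a closed definable set $F \subseteq P \times P$ \emph{small} if there is $k_F \in \N$ such that $F$ contains no pair of $k$-variants with $k \ge k_F$. By Proposition \ref{prop:sections}, it is enough to find a pair $(p,q)$ that lies in no small set and satisfies $y_0^p \mathrel{E} y_0^q$. Working in $W$, enumerate the small sets as $(F_n)_{n \in \N}$ and the dense open subsets of $\Q$ in $M$ as $(\mathcal{D}_n)_{n \in \N}$.

Let $T_n$ denote the tree whose $k$th level consists of the functions from $\{j \mid k \le j < n\}$ to $2^n$. The parent of a vertex on level $k$ is its restriction on level $k+1$, and the levels $k \ge n$ are singletons. Truncation maps $T_{n+1}$ onto $T_n$, and each $g \in (2^\N)^\N$ determines a branch of $T_n$ beginning on level zero. An \emph{approximation} on $T_n$ assigns a definable set $S_t \subseteq L$ to each vertex $t$, with $S_t = L$ for all but finitely many $t$, in such a way that there is a \emph{realization}: a choice of steps $e_t \in S_t$, each ending where the step at its parent begins. The sets along any branch form a condition in $\Q$, after deleting trailing copies of $L$.

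Given an approximation, fix a level beyond $n$ above which all sets are $L$, and replace each $S_t$ up to that level with the set of steps that occur at $t$ in some realization. Every realization of a union of branches then extends to the whole tree. So we can shrink the sets along a union of branches in any way that leaves this union realizable. In particular, we can put the condition along any one branch into $\mathcal{D}_n$.

Suppose now that $F$ is small and that two distinct branches first meet on level $k \ge k_F$. Prune the approximation as above, and fix $q \in P$ through the second branch. Some walk through the first $k$ sets of the first branch ends at $y_k^q$. It can be taken to be Markov: otherwise, restricting to the definable set of endpoints for which this fails would give a condition through which no Markov walk passes. It can then be taken to be independent from $q$ over $y_k^q$. This yields a $k$-variant $p$ of $q$ through the first branch. As $(p,q) \notin F$, the walks $p$ and $q$ pass through conditions that determine a rectangle missing $F$. Intersecting the sets along the two branches with the terms of these conditions leaves the branches realized by $p$ and $q$.

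We now construct approximations on the trees $T_n$ recursively. At stage $n$, pull back the previous approximation, and use finitely many of the above operations to ensure that:
\begin{itemize}
\item the condition along each branch is in $\mathcal{D}_n$;
\item if $m \le n$ and two distinct branches first meet on a level $k \ge k_{F_m}$, then their conditions determine a rectangle missing $F_m$.
\end{itemize}
For $g \in (2^\N)^\N \cap W$, the conditions along its branches generate a generic filter, and hence a walk $p_g \in P$. The $k$th step of $p_g$ is determined by the sets on level $k$, so it depends only on $(g(j))_{j \ge k}$. If $g$ and $h$ are not $\Eone$-related, then the levels on which their branches first meet tend to infinity, so $(p_g, p_h)$ lies in no small set.

The map $\phi(g) = \pi_0(y_0^{p_g})$ is therefore a continuous homomorphism from $\Eone$ to $E$, coded in a model $M[c] \subseteq W$. By absoluteness, it is also a homomorphism in the real universe, where it cannot be a reduction. By absoluteness again, there are $g, h \in M[c]$ that are not $\Eone$-related but satisfy $\phi(g) \mathrel{E} \phi(h)$. Then $(p_g, p_h)$ is as desired.
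\end{proof}

The reason for allowing an arbitrary point $u$ in a step is that the entire remainder of a walk can then be packed into one step.

\begin{proposition} \label{prop:jump}
Suppose that $p \in P$, $p_{\le n}$ is $(s,U)$-stable, $y^*$ is good for $p$, and $p_{\le n} \perp_{y_n} (p_{\ge n}, y^*)$. Then $\ol{G_{s,U}(p)}$ meets $\Gamma y^*$.
\end{proposition}

\begin{proof}
As $y^*$ is good for $p$, we have $y_n \sim y^*$. So $(y_n, p_{\ge n}, y^*)$ is a step, and it extends $p_{\le n}$ to a Markov walk $r$. By stability, there exists $z \in G_{s,U}(r)$. Then $z \to_r y^*$, and as $p \in M[r]$, it follows that $z \to_p y^*$. By transitivity, $z$ is good for $p$. So $\ol{G_{s,U}(p)}$ is a closed $p$-definable set containing $z$, and therefore meets $\Gamma y^*$.
\end{proof}

\begin{theorem} \label{thm:large}
There is a large pair.
\end{theorem}

\begin{proof}
Fix $p$ and $q$ as in Proposition \ref{prop:fusion}. We first check that $y_0^p$ is good for $q$. Suppose that $A \ni y_0^p$ is closed and $q_{\le n}$-definable. The set of walks in $P$ beginning in $A$ is closed and $q$-definable, so it contains a $k$-variant $r$ of $q$ with $k \ge n$. Then $y_0^r \sim y_k^q$, and $y_0^r$ is independent from $q$ over $y_k^q$. Hence $y_0^r \to_q y_k^q \to_{q_{\le n}} y_n^q$, so $A$ meets $\Gamma y_n^q$. Symmetrically, $y_0^q$ is good for $p$.

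Fix $y \perp_q p$ that is good for $q$. The pairs $(s,U)$ with $G_{s,U}(p) \neq \emptyset$ form a non-empty poset in $M[p]$, in which conditions are strengthened by extending $s$ and shrinking $U$. A filter on it that is generic over $M[p,y]$ determines points $d \in \N^\N$ and $z \in Y$. As $D$ is closed, we have $(\pi_0(y_0^p), \pi_0(z), d) \in D$, so $y \mathrel{E} z$.

Suppose, towards a contradiction, that $(y,z)$ is not large. Fix a closed $y$-definable set $A \ni z$ and $y^* \sim y$ with $A \cap \Gamma y^* = \emptyset$. The set of such $y^*$ is $y$-definable, so we can assume that $y^* \perp_y q$. Then $y^* \to_q y$, so $y^*$ is good for $q$.

Some condition $(s,U)$ forces that $z \in A$. Then $G_{s,U}(p) \subseteq A$, since otherwise this set would meet a definable set $U'$ disjoint from $A$, and $(s, U \cap U')$ would force the contrary. Fix $n$ for which $p_{\le n}$ is $(s,U)$-stable, and set
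\[
H = \{r \in P \mid r_{\le n} \text{ is $(s,U)$-stable and } G_{s,U}(r) \subseteq A\}.
\]
This set is $y$-definable. It is also closed, since the inclusion says that $G_{s,U}(r)$ misses each definable set disjoint from $A$, and each of these requirements on $r$ is definable. As $p \perp_q y$, Proposition \ref{prop:indep}(5) yields a closed $q$-definable subset of $H$ containing $p$. This subset contains a $k$-variant $r$ of $q$ for some $k \ge n$, and we can assume that $r \perp_q y^*$. Then
\begin{equation} \label{eq:indep}
r_{\le k} \perp_{y_k^q} (q, y^*).
\end{equation}

Suppose that $\ell \ge k$, and let $c$ be the common part of $q$ and $r$ between $y_k^q$ and $y_\ell^q$. Then $y^* \to_c y_\ell^q$, and \eqref{eq:indep} gives $y^* \perp_c r_{\le k}$, so $y^* \to_{r_{\le \ell}} y_\ell^r$. Thus $y^*$ is good for $r$. It also follows from \eqref{eq:indep} that $y^* \perp_{r_{\ge k}} r$, so $y^* \perp_{r_{\ge n}} r_{\le n}$. Together with Proposition \ref{prop:walks}(1), this gives $r_{\le n} \perp_{y_n^r} (r_{\ge n}, y^*)$. Proposition \ref{prop:jump} now shows that $\Gamma y^*$ meets $\ol{G_{s,U}(r)} \subseteq A$, a contradiction.
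\end{proof}

\begin{proposition} \label{prop:largeclosure}
Suppose that $(y,z)$ is large.
\begin{enumerate}
\item $y \sim z$, and every pair in $\Gamma y \times \Gamma z$ is large.
\item If $x \sim y$ and $x \perp_y z$, then $(x,z)$ is large.
\item Every $x \sim y$ is the first coordinate of a large pair.
\end{enumerate}
\end{proposition}

\begin{proof}
Statement (1) is immediate. For (2), suppose that $A \ni z$ is closed and $x$-definable, and misses $\Gamma y^*$ for some $y^* \sim x$. We can assume that $y^* \perp_x y$, in which case $y^* \sim y$. Then $z \to_y y^*$, so $z \to_{y,x} y^*$, a contradiction. For (3), choose $z$ independent from $x$ over $y$ and apply (2).
\end{proof}

\section{Neutral points} \label{sec:neutral}

We say that a point $w$ is \emph{neutral} for $y \in Y$ if $x \perp_{\pi_i(x)} w$ for all $i < 2$ and $x \in \Gamma y$. In this section, we show that some $y$ is $E$-related to a point that is neutral for it.

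\begin{proposition} \label{prop:neutral}
A point $w$ is neutral for $y$ if and only if $\tau$ and $\tau_w$ agree on $\Gamma y \cap [x]_i$ for all $i < 2$ and $x \in \Gamma y$.
\end{proposition}

\begin{proof}
Necessity follows from Proposition \ref{prop:indep}(5). Conversely, if the topologies agree, then every $(\pi_i(x), w)$-definable set containing $x$ contains all points of $\Gamma y$ in a neighborhood of $x$ in $[x]_i$. As these are dense in the neighborhood, the set is not $\tau_{\pi_i(x)}$-nowhere dense.
\end{proof}

A \emph{neutral family} is a basic set $B$ of pairs $(y,w)$, with $w$ neutral for $y$, such that $B_{\gamma y} = B_y$ for all $\gamma \in \Gamma$ and $y \in Y$. For $1 \le n \le \omega$, let $B^{(n)}$ denote the basic set of pairs $(y, \vec{w})$ for which $\vec{w} \in (B_y)^n$ is generic over $M[y]$ for the finite-support power of the algebra of $B_y$.

\begin{proposition} \label{prop:power}
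If $B$ is a neutral family, then so too is $B^{(n)}$.
\end{proposition}

\begin{proof}
Invariance holds because $M[\gamma y] = M[y]$. Suppose that $(y, \vec{w}) \in B^{(n)}$ lies in a definable set $S$. By the forcing theorem, there are finitely many definable sets $S_j \ni (y, w_j)$ such that $S$ contains every $(y', \vec{w}') \in B^{(n)}$ with $(y', w_j') \in S_j$ for all $j$. So $S^{\vec{w}}$ contains $\Gamma y \cap \bigcap_j S_j^{w_j}$, which contains a $\tau$-neighborhood of $y$ in $\Gamma y \cap [y]_i$. The same applies at every point of $\Gamma y$, so $\vec{w}$ is neutral for $y$ by Proposition \ref{prop:neutral}.
\end{proof}

Suppose that $\calS$ is a non-empty family of non-empty definable subsets of $Y \times Y$, indexed in $M$ and ordered by inclusion. Let $\Gamma$ act on the first coordinate. We say that $\calS$ is \emph{saturated} if:
\begin{enumerate}
\item[(i)] It is closed under the action of $\Gamma$ and under non-empty intersections with definable rectangles.
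\item[(ii)] For all $i < 2$ and $S \in \calS$, there are a definable set $U \subseteq Y$ and a subset $S' \in \calS$ of $U \times Y$ such that $\Gamma y \cap [y]_i \cap U \subseteq S^z$ for all $(y,z) \in S'$.
\end{enumerate}
Setting $U_\gamma = \{y \in Y \mid \gamma y \in [y]_i \cap U\}$, the last requirement says that
\begin{equation} \label{eq:sat}
\gamma \bigl(S' \cap (U_\gamma \times Y)\bigr) \subseteq S \quad \text{for all } \gamma \in \Gamma.
\end{equation}
In particular, $S' \subseteq S$. By (i), an $M$-generic filter on $\calS$ in $W$ induces a generic ultrafilter on the algebra of $Y$ in each coordinate. It therefore determines a pair in $Y \times Y$, which lies in the closure of each member of the filter.

\begin{proposition} \label{prop:saturated}
Suppose that $\calS$ is saturated and $(y,z)$ is the pair determined by a generic filter $H \subseteq \calS$. Then $z$ is neutral for $y$.
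\end{proposition}

\begin{proof}
Suppose that $i < 2$ and $T \ni (y,z)$ is definable, and fix $S \in H$ forcing that the generic pair is in $T$. By genericity, there are $U$ and $S' \in H$ as in (ii). If $\gamma y \in [y]_i \cap U$, then $S' \cap (U_\gamma \times Y) \in H$, so the generic filter $\gamma H$ contains $S$ by \eqref{eq:sat}, and hence $(\gamma y, z) \in T$. Thus $T^z$ contains $\Gamma y \cap [y]_i \cap U$. The same applies to the translates of $H$, so $z$ is neutral for $y$ by Proposition \ref{prop:neutral}.
\end{proof}

\begin{proposition} \label{prop:largesaturated}
The closures of the non-empty definable sets of large pairs form a saturated family.
\end{proposition}

\begin{proof}
Only (ii) requires proof. Suppose that $S$ is in the family, and fix a large pair $(y,z) \in S$. Fix $y' \in [y]_i$ independent from $y$ over $\pi_i(y)$. As $\Gamma y$ is dense in $[y]_i$, we have $y' \to_{\pi_i(y)} y$, so $y \sim y'$ by Proposition \ref{prop:arrow}(2). By Proposition \ref{prop:largeclosure}, there is a large pair $(y',z')$ with $z' \perp_{y'} y$, and then $(y,z')$ is large. Note that $y \perp_{\pi_i(y)} z'$.

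As $y \sim z'$ and $(y,z)$ is large, the closed set $S_y$ meets $\Gamma z'$. After translating $z'$, we can assume that $(y,z') \in S$. By Proposition \ref{prop:indep}(5), there is a definable set $U \ni y$ with $[y]_i \cap U \subseteq S^{z'}$. So the set $T$ of large pairs $(x,x') \in U \times Y$ with $[x]_i \cap U \subseteq S^{x'}$ is non-empty. It satisfies \eqref{eq:sat} in place of $S'$, and since $S$ is closed, so does $S' = \ol{T}$.
\end{proof}

\begin{proposition} \label{prop:rectangle}
Suppose that $F \subseteq Y \times Y$ is a closed definable set containing a large pair. Then there are $(x,x') \in \Delta$, a point $w$ that is neutral for $x$, and a $w$-definable rectangle $R$ with $(x,x') \in R \subseteq F$.
\end{proposition}

\begin{proof}
Fix a large pair $(y,z) \in F$ and a large pair $(z,z')$ with $z' \perp_z y$. Then $y \sim z'$, so after translating $z'$, we can assume that $z' \in F_y$. By Propositions \ref{prop:indep}(5) and \ref{prop:sections}(2), there is a closed definable set $F' \subseteq Y \times Y$ with $z' \in F'_z \subseteq F_y$. As $(z,z')$ is large and $y \sim z$, there exists $\delta \in \Gamma$ with $\delta y \in F'_z$. So the large pair $(y,z)$ is in the definable set
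\[
T = \{(x,w) \in Y \times Y \mid \delta x \in F'_w \subseteq F_x\}.
\]
Each section $T^w$ is closed, so $T$ is closed by Proposition \ref{prop:sections}(1). Force with the family of Proposition \ref{prop:largesaturated} below the closure of the set of large pairs in $T$. By Proposition \ref{prop:saturated}, this yields $(x,w) \in T$ with $w$ neutral for $x$. If $x_0, x_1 \in T^w$, then $\delta x_1 \in F'_w \subseteq F_{x_0}$. So $x' = \delta x$ and $R = T^w \times \delta T^w$ are as desired.
\end{proof}

The neutral points obtained so far need not be $E$-related to the points for which they are neutral. To remedy this, we adjoin enough of them and then run the entire argument again.

\begin{theorem} \label{thm:neutral}
There are $y, z \in Y$ such that $y \mathrel{E} z$ and $z$ is neutral for $y$.
\end{theorem}

\begin{proof}
For a definable set $A \subseteq \Delta$, let $\Int A$ denote the set of $(x,x') \in \Delta$ that have a \emph{witness}: a point $w$, neutral for $x$, for which there is a $w$-definable rectangle $R \ni (x,x')$ with $R \cap \Delta \subseteq A$. We can shrink $R$ so that $w$ is neutral for every point of its first side, so $\Int \Int A = \Int A$. Let $\calS$ denote the family of non-empty definable sets $O \subseteq \Delta$ with $O = \Int O$. As $\Delta$ is basic, this family is indexed in $M$.

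We claim that $\calS$ is saturated. Condition (i) is clear. For (ii), suppose that $(x,x') \in O \in \calS$, with witness $w$ and rectangle $R_0 \times R_1$. By neutrality, there is a definable set $U \ni x$ with $\Gamma x \cap [x]_i \cap U \subseteq R_0$. Set
\begin{align*}
R_0' & = \{y \in U \mid \Gamma y \cap [y]_i \cap U \subseteq R_0\}, \\
O' & = \{(y,z) \in \Delta \cap (U \times Y) \mid \Gamma y \cap [y]_i \cap U \subseteq O^z\}.
\end{align*}
The rectangle $R_0' \times R_1$ shows that $(x,x') \in \Int O'$, so $\Int O'$ is as required.

By Proposition \ref{prop:basic}, there is a neutral family $B$ such that $B_x$ contains a witness for $(x,x')$ and $O$ whenever $(x,x') \in O \in \calS$. If $(x,w) \in B^{(\omega)}$, then by genericity such a witness occurs among the terms of $w$, and $w$ is neutral for $x$ by Proposition \ref{prop:power}. Hence:
\begin{itemize}
\item[($*$)] If $(x,w) \in B^{(\omega)}$ and $(x,x') \in O \in \calS$, then $w$ is a witness for $(x,x')$ and $O$.
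\end{itemize}
In particular, $\calS$ is closed under non-empty finite intersections.

Fix $w$ for which the $w$-basic set $Y' = \{x \mid (x,w) \in B^{(\omega)}\}$ is non-empty. This set is $\Gamma$-invariant, and we claim that it is a frame relative to $w$. Suppose that $x, x' \in Y'$ and $x' \in [x]_i$. By Proposition \ref{prop:indep}(5), every $w$-definable set containing $x'$ contains all points of some $\tau$-neighborhood of $x'$ in $[x]_i$ that are independent from $w$ over $\pi_i(x)$. It therefore meets $\Gamma x \cap [x]_i$, as required.

Theorem \ref{thm:large} now yields a pair $(y,z) \in Y' \times Y'$ that is large relative to $w$. In particular, $y \mathrel{E} z$. Let $H$ denote the set of $O \in \calS$ for which there is a $w$-definable rectangle $R \subseteq Y' \times Y'$ with $(y,z) \in R$ and $R \cap \Delta \subseteq O$. Every such rectangle meets $\Delta$, because $y \sim z$ relative to $w$. So $H$ is a filter.

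To see that $H$ is $M$-generic, suppose that $\mathcal{D} \in M$ is a dense subset of $\calS$ disjoint from $H$. Let $F$ be obtained from $Y' \times Y'$ by removing every $w$-definable rectangle whose intersection with $\Delta$ is contained in a member of $\mathcal{D}$. Then $F$ is $w$-definable and $(\tau_w \times \tau_w)$-closed, it contains $(y,z)$, and it is disjoint from $\bigcup \mathcal{D}$ by ($*$). The relativization of Proposition \ref{prop:rectangle} yields $(x,x') \in \Delta$, a point $w'$ that is neutral for $x$ relative to $w$, and a $(w,w')$-definable rectangle $R$ with $(x,x') \in R \subseteq F$. By Proposition \ref{prop:neutral} and its relativization, $(w,w')$ is neutral for $x$. So $\Int(\Delta \setminus \bigcup \mathcal{D})$ is non-empty, which contradicts the density of $\mathcal{D}$.

The pair determined by $H$ is $(y,z)$, so $z$ is neutral for $y$ by Proposition \ref{prop:saturated}.
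\end{proof}

\section{Free perfect sets} \label{sec:free}

Here we prove the main technical theorem. The frame to which we apply Theorem \ref{thm:neutral} comes from the following variant of an argument in [HKL90].

\begin{proposition} \label{prop:pairs}
Suppose that $E$ is a Borel equivalence relation on a Polish space $X$ that is not $\sigma$-smooth. Then there are a non-empty Polish space $A$ and a Borel map $\psi \colon A \to E$ such that $\psi^{-1}(F)$ is meager for every smooth subequivalence relation $F$ of $E$.
\end{proposition}

\begin{proof}
By relativizing, we can assume that $X = \N^\N$ and $E$ is $\Delta^1_1$. Topological notions refer to the Gandy--Harrington topologies. Write $\ker f = \{(x,x') \mid f(x) = f(x')\}$. Remove from $E$ all sets $\ker f \subseteq E$, where $f \colon X \to 2^\N$ is $\Delta^1_1$. What remains is a non-empty $\Sigma^1_1$ set. Let $A$ be the set of its low points, and let $\psi$ be the inclusion.

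Suppose, towards a contradiction, that $f \colon X \to 2^\N$ is Borel, $\ker f \subseteq E$, and $\ker f$ is comeager in a non-empty $\Sigma^1_1$ set $R \subseteq A$. Let $F$ denote the $\Sigma^1_1$ equivalence relation generated by $R$. We claim that every pair outside $E$ is separated by an $F$-invariant $\Delta^1_1$ set.

Otherwise, the counterexamples form a non-empty $\Sigma^1_1$ set disjoint from $\ker f$. So there are $j < 2$, $n \in \N$, and a non-empty $\Sigma^1_1$ set $S$ of counterexamples such that $f(x)(n) = j \neq f(x')(n)$ for comeagerly many $(x,x') \in S$. Say that a $\Sigma^1_1$ subset of $X$ has \emph{color} $j$ if $f(x)(n) = j$ for comeagerly many of its points. As projections are continuous and open, a Borel set is comeager in the projection of a $\Sigma^1_1$ set if and only if its preimage is comeager in that set. So the two projections of $S$ have opposite colors. For the same reason, colors pass to images under $R$ and $R^{-1}$, and hence to $F$-saturations. The $F$-saturations of the two projections are therefore disjoint, so they are separated by an $F$-invariant $\Delta^1_1$ set. This contradicts the choice of $S$ and proves the claim.

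By $\Delta^1_1$ selection, a single $\Delta^1_1$ sequence of $F$-invariant sets separates all pairs outside $E$. It defines a $\Delta^1_1$ function $f' \colon X \to 2^\N$ with $R \subseteq \ker f' \subseteq E$, contradicting the definition of $A$.
\end{proof}

Suppose that $Z$ is a Polish space and $\Lambda \subseteq X \times Z$ is an analytic set, coded in $M$, each of whose sections $\Lambda^v$ is contained in a single $E$-class. If $C$ is an $E$-class and $\emptyset \neq \Lambda^v \subseteq C$ for some such $\Lambda$, then we call $v$ a \emph{tag} of $C$. Every element of $C$ is a tag of $C$.

\begin{theorem} \label{thm:main}
Suppose that $E$ is a Borel equivalence relation on a Polish space $X$, that $E$ is not essentially countable, and that there is no continuous embedding of $\Eone$ into $E$. Then there are a generic extension $N$ of $M$, a point $x^* \in X \cap N$, a poset $\PP \in N$, and a $\PP$-name $\dot{x} \in N$ for an element of $[x^*]_E$, such that if $H_1, \ldots, H_n \subseteq \PP$ are mutually generic over $N$, then no tag of $[x^*]_E$ belongs to $N \cap M[\dot{x}^{H_1}, \ldots, \dot{x}^{H_n}]$.
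\end{theorem}

\begin{proof}
By Theorem \ref{thm:dRM}, the relation $E$ is not $\sigma$-smooth. As $\sigma$-smoothness is upward absolute, the same holds in $M$. Apply Proposition \ref{prop:pairs} in $M$. Let $Y$ denote the set of points $y = (a,c)$ of $A \times 2^\N$ that are Cohen generic over $M$, and set $(\pi_0(y), \pi_1(y)) = \psi(a)$. Let $\Gamma$ denote the group of definable permutations $\gamma$ of $Y$ with $\pi_0(\gamma y) \mathrel{E} \pi_0(y)$ for all $y$. These correspond to automorphisms of the algebra of $Y$, so we can view $\Gamma$ as an element of $M$.

We check that this is a frame. In $M[\pi_i(y)]$, the algebra of $[y]_i$ has a countable dense subset, and it is atomless because of the coordinate $c$. It is therefore the Cohen algebra. By homogeneity, every non-empty open subset of $[y]_i$ contains a point $y' \neq y$ with $M[y'] = M[y]$. Each of $y$ and $y'$ is then the image of the other under a definable function. So $y$ is sent to $y'$ by a definable $\pi_i$-preserving bijection between disjoint definable sets, and this extends to an involution in $\Gamma$.

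Next we check that if $y \in Y$ and $x_i = \pi_i(y)$, then no tag $v$ of $[x_0]_E$ is in $M[x_0] \cap M[x_1]$. By genericity, $(x_0,x_1)$ lies in no smooth subequivalence relation of $E$ coded in $M$. In particular, $x_0 \neq x_1$. If $v$ is in both models, then, since Cohen forcing is ccc, there is a Borel function $f \colon X \to Z$ coded in $M$ with $f(x_0) = f(x_1) = v$. Let $\Lambda$ witness that $v$ is a tag. The analytic set $S = \{x \in X \mid \Lambda^{f(x)} \cap [x]_E \neq \emptyset\}$ contains $x_0$ and $x_1$, and $\ker f \cap (S \times S) \subseteq E$. By the first reflection theorem [Kec95, Theorem 35.10] in $M$, the same inclusion holds for a Borel set $S' \supseteq S$. The union of $\ker f \cap (S' \times S')$ with equality is then a smooth subequivalence relation containing $(x_0,x_1)$, a contradiction.

By Proposition \ref{prop:Eone} and Theorem \ref{thm:neutral}, there is a non-empty neutral family $B \subseteq Y \times Y$ consisting of $E$-related pairs. Fix $y$ with $B_y \neq \emptyset$. Set $N = M[y]$ and $x^* = \pi_0(y)$, let $\PP$ consist of the non-zero elements of the algebra of $B_y$, and let $\dot{x}$ name the image under $\pi_0$ of the generic point. If $(y, \vec{z}) \in B^{(n)}$, then $\vec{z}$ is neutral for $y$ by Proposition \ref{prop:power}, so
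\[
N \cap M[\vec{z}] \subseteq M[y] \cap M[\pi_i(y), \vec{z}] = M[\pi_i(y)] \quad \text{for } i < 2.
\]
This proves the conclusion for filters in $W$. Any failure of the conclusion is forced by a condition, and so would also occur for filters in $W$.
\end{proof}

We will use Theorem \ref{thm:main} as follows. Below any given condition, the usual splitting construction yields filters $(H_t)_{t \in 2^\N}$ on $\PP$, any finitely many of which are mutually generic over $N$, such that $\{t \mid r \in H_t\}$ is open for all $r \in \PP$. Set $x_t = \dot{x}^{H_t}$, and for finite $a \subseteq 2^\N$, set
\[
M_a = M[(x_t)_{t \in a}] \quad \text{and} \quad N_a = N[(H_t)_{t \in a}].
\]
Then $M_a \subseteq N_a$, $N_a \cap N_b = N_{a \cap b}$, and no tag of $[x^*]_E$ is in $N \cap M_a$. Consequently,
\begin{equation} \label{eq:free}
\text{no tag of $[x^*]_E$ is in } \textstyle\bigcap_{t \in a} M_{a \setminus \{t\}}
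\end{equation}
for non-empty finite $a \subseteq 2^\N$. In particular, the continuous map $t \mapsto x_t$ is injective.

\begin{proof}[Proof of Theorem \ref{intro:hull}]
If $\rho$ is a Borel reduction of $E$ to a countable Borel equivalence relation $F$, then $h(a) = [\rho(a)]_F$ is a hull with no free set of size two. Together with Proposition \ref{prop:Eone}, this shows that the two conditions are mutually exclusive.

Suppose now that $E$ satisfies the hypotheses of Theorem \ref{thm:main} and $h$ is a hull for $E$. Choose $M$ containing a code for $h$. The hull of $\{x_t \mid t \in a\}$ consists of tags of $[x^*]_E$. It is also a countable Borel set coded in $M_a$, and is therefore contained in $M_a$. So $\{x_t \mid t \in 2^\N\}$ is $h$-free by \eqref{eq:free}.
\end{proof}

\section{Complexes and graphs} \label{sec:complexes}

In this section, we show that thin complexes leave no room for the configuration just constructed. We use augmented oriented chains over $\Bbbk$, so that the empty simplex generates the chains of degree $-1$. The following is a form of the topological Helly theorem, with the usual algebraic proof of Sperner's lemma.

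\begin{proposition} \label{prop:helly}
Suppose that $K$ is a complex, $k \in \N$, $I$ is a non-empty finite linear order, and $(V(a))_{a \subseteq I}$ is an increasing family of sets of vertices. Suppose that for each $a \subseteq I$, there is a chain $\sigma(a)$ of degree $k - 1 + |a|$ with vertices in $V(a)$, such that
\begin{equation} \label{eq:chain}
\partial \sigma(a) = \sum_{j < |a|} (-1)^j \sigma(a \setminus \{a_j\})
\end{equation}
for all non-empty $a = \{a_0 < a_1 < \cdots\}$. If $\sigma(I) = 0$, then $\sigma(\emptyset)$ is the boundary of a chain with vertices in $V_0 = \bigcap_{i \in I} V(I \setminus \{i\})$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a linear functional $\lambda$ on the chains with vertices in $V_0$ that vanishes on the boundaries of such chains, vanishes outside degree $k-1$, and satisfies $\lambda(\sigma(\emptyset)) = 1$. For each vertex $v \notin V_0$, fix $r(v) \in I$ with $v \notin V(I \setminus \{r(v)\})$. Note that $r(v) \in a$ whenever $v \in V(a)$.

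Up to sign, every oriented simplex is of the form $[v_0, \ldots, v_j] \wedge \theta$, where $j \ge -1$, the $v_i$ are outside $V_0$, and $\theta$ has vertices in $V_0$. Send it to $\lambda(\theta) [r(v_0), \ldots, r(v_j)]$. This defines a linear map $\Phi$ into the chains of the full simplex on $I$, which commutes with $\partial$ since $\lambda \circ \partial = 0$.

We show by induction that $\Phi(\sigma(a)) = [a]$. This holds for $a = \emptyset$. Otherwise, $\Phi(\sigma(a))$ has degree $|a| - 1$ and vertices in $a$, so it is a multiple of $[a]$, and its boundary is $\partial [a] \neq 0$ by \eqref{eq:chain} and the induction hypothesis. In particular, $\sigma(I) \neq 0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:thin}]
The conditions are mutually exclusive by Proposition \ref{prop:Eone}. Suppose, towards a contradiction, that both fail. Write $E = \bigcup_{j \in \N} E_j$, fix Borel reductions $\rho_j$ of $E_j$ to $E_{K_j}$ with $K_j$ thin and analytic, and choose $M$ containing a code for the sequence of these objects. Apply Theorem \ref{thm:main}. Some condition forces that $\dot{x} \mathrel{E_j} x^*$ for a particular $j$, and we construct $(H_t)_{t \in 2^\N}$ below it.

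Set $K = K_j$ and $\rho = \rho_j$, and let $C$ denote the component of $\rho(x^*)$. Then $\rho(x_t) \in C$ for all $t$, and the set $\Lambda = \{(x,v) \mid \rho(x) \mathrel{E_K} v\}$ shows that every vertex of $C$ is a tag of $[x^*]_E$.

Suppose first that $C$ is acyclic and has finite dimension $d$. Fix $I \subseteq 2^\N$ of cardinality $d + 2$, and set $V(a) = C \cap M_a$. Let $\sigma(\emptyset)$ be the empty simplex and $\sigma(\{t\}) = [\rho(x_t)]$. If $|a| \ge 2$ and $\sigma(b) \in M_b$ has been defined for all $b \subsetneq a$, then the right side of \eqref{eq:chain} is a cycle of $C$ belonging to $M_a$. That it bounds a chain of $C$ is a true $\Sigma^1_1$ statement with parameters in $M_a$, so there is such a chain $\sigma(a) \in M_a$. The chain $\sigma(I)$ has degree $d+1$, and is therefore zero. Proposition \ref{prop:helly} then yields a vertex in $\bigcap_{t \in I} V(I \setminus \{t\})$, contradicting \eqref{eq:free}.

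It remains to show that the $1$-skeleton of $C$ contains a subdivision of the complete graph on $\mathfrak{c}$ vertices. Fix distinct $s, t \in 2^\N$. By absoluteness, there is an injective path from $\rho(x_s)$ to $\rho(x_t)$ in $M_{\{s,t\}}$. Its vertices are tags, so none of them is in $N = N_{\{s\}} \cap N_{\{t\}}$. It therefore has a subpath that begins in $N_{\{s\}} \setminus N$, ends in $N_{\{t\}} \setminus N$, and has all interior vertices in $N_{\{s,t\}} \setminus (N_{\{s\}} \cup N_{\{t\}})$.

Write the endpoints as $\dot{u}^{H_s}$ and $\dot{v}^{H_t}$, where $\dot{u}, \dot{v} \in N$ are $\PP$-names. The existence of such a path between the values of these names is forced by a condition in $H_s \times H_t$. So there are disjoint neighborhoods $P_0$ of $s$ and $P_1$ of $t$ such that, for all $(s',t') \in P_0 \times P_1$, there is a path from $\dot{u}^{H_{s'}}$ to $\dot{v}^{H_{t'}}$ with the corresponding properties. As $N_a \cap N_b = N_{a \cap b}$, the vertices $\dot{u}^{H_{s'}}$ and $\dot{v}^{H_{t'}}$ are pairwise distinct, and the interiors of the paths avoid these vertices and one another. We have thus found a subdivision of the complete bipartite graph with $\mathfrak{c}$ vertices on each side, and this contains a subdivision of the complete graph on $\mathfrak{c}$ vertices.
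\end{proof}

To see that the hypotheses are sharp, recall that the countable power of eventual equality on $2^\N$ is not essentially countable, and that $\Eone$ is not Borel reducible to it, since it is an orbit equivalence relation [KL97, Theorem 4.2]. As its classes have cardinality $\mathfrak{c}$, no larger complete graph can be used in condition (b). The following fact deals with condition (a).

\begin{proposition} \label{prop:sharp}
Every Borel equivalence relation $E$ on a Polish space $X$ is Borel bireducible with $E_K$ for a Borel complex $K$ with contractible components, in which the star of every vertex is finite-dimensional.
\end{proposition}

\begin{proof}
Let $K$ be the complex on $X \times \N$ generated by the sets $a \times \{n, n+1\}$, where $a$ is a subset of an $E$-class with at most $n+1$ elements. Its stars are finite-dimensional, and its components are the sets $[x]_E \times \N$. The maps $f_m(x,n) = (x, \max(m,n))$ are simplicial, $f_0$ is the identity, and $f_m$ is contiguous to $f_{m+1}$. Every finite subcomplex of a component is sent into a single simplex by some $f_m$. So the homotopy groups of each component vanish, and it is therefore contractible.
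\end{proof}

\section{Complete sets} \label{sec:complete}

The first alternative in Theorem \ref{intro:thin} cannot be strengthened to countability on a complete Borel set, as smooth relations need not have Borel transversals. To obtain Theorem \ref{intro:dimension}, we extend Hjorth's selection theorem [Hjo08] to all finite dimensions. Given $x \in (\N^\N)^n$ and $i < n$, let $x^{(i)}$ denote the result of deleting the $i$th term of $x$.

\begin{proposition} \label{prop:hyp}
Suppose that $A \subseteq \N^\N$ is a non-empty $\Delta^1_1$ set with no $\Delta^1_1$ element, and $n \ge 1$. Then there exists $x \in A^n$ such that $A \cap \bigcap_{i<n} \Delta^1_1(x^{(i)}) = \emptyset$.
\end{proposition}

\begin{proof}
The set $S_n$ of such $x$ is $\Sigma^1_1$, and $S_1 = A$. Suppose that $S_n \neq \emptyset$, and fix $c \in A$. It is enough to show that, in the Gandy--Harrington topology, comeagerly many $x \in (\N^\N)^n$ satisfy
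\[
\Delta^1_1(x) \cap \Delta^1_1(x^{(i)}, c) \subseteq \Delta^1_1(x^{(i)}) \quad \text{for all } i < n,
\]
since $(x,c) \in S_{n+1}$ for every such $x \in S_n$.

If $x$ is low, then every real in $\Delta^1_1(x)$ is the image of $x$ under a $\Delta^1_1$ function. Fix such a function $f$ and $i < n$, and let $S$ denote the $\Sigma^1_1$ set of low $x$ with $f(x) \notin \Delta^1_1(x^{(i)})$. The function $f$ is continuous. It is not constant on any non-empty relatively open subset of a fiber of $x \mapsto x^{(i)}$ in $S$, as the constant value would be a $\Sigma^1_1(x^{(i)})$ singleton and hence $\Delta^1_1(x^{(i)})$. So the co-analytic set of $x \in S$ with $f(x) \in \Delta^1_1(x^{(i)}, c)$ is meager in every fiber. It is therefore meager, by the Kuratowski--Ulam theorem for continuous open maps [MT13, Theorem A.1].
\end{proof}

\begin{proposition} \label{prop:fillings}
Suppose that $K$ is a finite-dimensional $\Delta^1_1$ complex on a subset of $\N^\N$, $k \in \N$, and the reduced homology of $K$ vanishes in all degrees $j \ge k$. Then every boundary $b$ of degree $k-1$ is the boundary of a $\Delta^1_1(b)$ chain.
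\end{proposition}

\begin{proof}
We proceed by downward induction on $k$. If $k > \dim K$, then $b = 0$. In general, the set $A$ of chains of degree $k$ with boundary $b$ is non-empty and $\Delta^1_1(b)$. Suppose that it has no $\Delta^1_1(b)$ element. Set $n = \dim K + 2$, and fix $(c_i)_{i<n} \in A^n$ as in the relativization of Proposition \ref{prop:hyp} to $b$.

For $a \subseteq n$, let $V(a)$ denote the set of vertices in $\Delta^1_1(b, (c_i)_{i \in a})$. Set $\sigma(\emptyset) = b$ and $\sigma(\{i\}) = c_i$. For $|a| \ge 2$, the right side of \eqref{eq:chain} is a cycle of degree at least $k$, and hence a boundary. By the induction hypothesis, it bounds a chain $\sigma(a)$ with vertices in $V(a)$. The degree of $\sigma(n)$ exceeds $\dim K$, so $\sigma(n) = 0$. Proposition \ref{prop:helly} then yields an element of $A$ with vertices in $\bigcap_{i<n} V(n \setminus \{i\})$, contradicting the choice of $(c_i)_{i<n}$.
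\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:dimension}]
We can assume that $X$ is uncountable. To show that $E_K$ is Borel, identify $X$ with $\N^\N$ through a Borel isomorphism, and relativize so that $K$ is $\Delta^1_1$. By Proposition \ref{prop:fillings} with $k = 1$, we have $x \mathrel{E_K} y$ if and only if $[y] - [x]$ bounds a $\Delta^1_1(x,y)$ chain. So the analytic relation $E_K$ is also co-analytic, and hence Borel.

By the Lusin--Novikov theorem [Kec95, Theorem 18.10], condition (1) implies that $E_K$ is essentially countable. In light of Theorem \ref{intro:thin}, it only remains to prove the converse. Suppose that $\rho$ is a Borel reduction of $E_K$ to a countable Borel equivalence relation $F$, and relativize so that $\rho$ and $F$ are also $\Delta^1_1$. The set
\[
S = \{v \in X \mid v \in \Delta^1_1(\rho(v))\}
\]
is $\Pi^1_1$ and has countable intersection with each component.

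The component of any $x \in X$ is $\Delta^1_1(\rho(x))$. Applying Proposition \ref{prop:fillings} to this component, with $k = 0$ and $b$ the empty simplex, we obtain a vertex $v \in \Delta^1_1(\rho(x))$ in it. As $F$ is countable, we have $\rho(x) \in \Delta^1_1(\rho(v))$, so $v \in S$. Since also $v \in \Delta^1_1(x)$, the $\Delta^1_1$ selection theorem yields a Borel function $f \colon X \to S$ with $x \mathrel{E_K} f(x)$ for all $x \in X$. By the separation theorem, there is a Borel set $B$ with $f(X) \subseteq B \subseteq S$. Then $B$ is $E_K$-complete and $E_K$ is countable on $B$.
\end{proof}

\section{References}

\noindent [CLM14] J. D. Clemens, D. Lecomte and B. D. Miller, \emph{Essential countability of treeable equivalence relations}, Adv. Math. 265 (2014), 1--31; arXiv:1408.3801

\noindent [dRM25] N. de Rancourt and B. D. Miller, \emph{A dichotomy for countable unions of smooth Borel equivalence relations}, J. Symb. Log., published online (2025); arXiv:2105.05362

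\noindent [Gab02] D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. 95 (2002), 93--150

\noindent [Hjo08] G. Hjorth, \emph{Selection theorems and treeability}, Proc. Amer. Math. Soc. 136 (2008), 3647--3653

\noindent [HKL90] L. A. Harrington, A. S. Kechris and A. Louveau, \emph{A Glimm--Effros dichotomy for Borel equivalence relations}, J. Amer. Math. Soc. 3 (1990), 903--928

\noindent [Jec03] T. Jech, \emph{Set theory}, third edition, Springer-Verlag, Berlin (2003)

\noindent [Kan97] V. Kanovei, \emph{An Ulm-type classification theorem for equivalence relations in Solovay model}, J. Symb. Log. 62 (1997), 1333--1351

\noindent [Kec95] A. S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics 156, Springer-Verlag, New York (1995)

\noindent [KL97] A. S. Kechris and A. Louveau, \emph{The classification of hypersmooth Borel equivalence relations}, J. Amer. Math. Soc. 10 (1997), 215--242

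\noindent [LZ20] P. B. Larson and J. Zapletal, \emph{Geometric set theory}, Mathematical Surveys and Monographs 248, Amer. Math. Soc. (2020)

\noindent [MT13] J. Melleray and T. Tsankov, \emph{Generic representations of abelian groups and extreme amenability}, Israel J. Math. 198 (2013), 129--167

\noindent [Sha21] A. Shani, \emph{Classifying invariants for $E_1$: a tail of a generic real}, arXiv:2112.12881

\noindent [Sol09] S. Solecki, \emph{The coset equivalence relation and topologies on subgroups}, Amer. J. Math. 131 (2009), 571--605

\end{document}
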